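\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem{Def}{Definition}
\newtheorem{Lm}{Lemma}
\newtheorem{Prop}[Lm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Universal area preserving maps form an open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An area preserving surface diffeomorphism is called universal if its renormalized iterations approximate every area preserving embedding of the disc. This property is known to hold on residual subsets of Newhouse domains. We prove that it is $C^r$-open for some finite $r$. It therefore holds on an open and dense set of maps with an elliptic periodic point.

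We also prove that the standard map is universal for every small nonzero parameter, and that the quadratic H\'enon map is universal for a whole interval of parameters.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper shows that {\it a surface map which reproduces all area preserving dynamics on small scales keeps this property after any small perturbation}. The reason is that {\it the stochastic layer of a weak pendulum resonance always contains a weaker resonance of the same kind}, and the resulting tower of layers lets a single map behave like a family with free parameters.

\subsection{Universal maps}

Let $M$ be a surface with an area form $\omega$, and let $B_R\subset\R^2$ be the closed disc of radius $R$ about the origin. ``Area preserving'' always means preserving the form. The following notion is due to Turaev \cite{T}; see also \cite[\S1.8]{BT}.

\begin{Def}
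A renormalized iteration of an area preserving map $f$ is a map $Q^{-1}\circ f^n\circ Q$, where $n\ge1$ and $Q$ is a smooth embedding of an open disc with constant Jacobian. The map $f$ is universal if every area preserving $C^\infty$ embedding $B_1\to\R^2$ is a $C^\infty$ limit of renormalized iterations of $f$ defined on $B_1$.
\end{Def}

Thus a universal map displays every robust phenomenon of area preserving dynamics in the disc. Gonchenko, Turaev and Shilnikov \cite{GTS} proved that universal maps are residual in the Newhouse domain. Gelfreich and Turaev \cite{GT} proved that they are residual among maps with an elliptic periodic point. A related $C^1$ theory in higher dimensions is due to Bonatti and D\'iaz \cite{BD}. More recently, universal dynamics was found in steady Euler flows \cite{BFP}, and in a collection of models of celestial mechanics with an unbounded number of bodies \cite{GM}.

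The results of \cite{GTS,GT} rest on homoclinic tangencies of higher and higher order, which are created and unfolded by infinitely many independent perturbations. This produces residual sets, which may be negligible in every probabilistic sense. It gives no information about a map that is written down explicitly.

\medskip
{\bf Main Question.} {\it Is universality typical in a stronger sense than Baire's, for instance in the sense of Kolmogorov studied in \cite{B}? Are the classical area preserving maps universal?}
\medskip

The first question has the strongest possible answer.

\begin{Thm}\label{t.open}
There is an integer $r$ such that, for every surface $(M,\omega)$, the set of universal maps is open in $\mathrm{Diff}^{\,\infty}(M,\omega)$ for the topology of $C^r$ convergence on compact sets.
\end{Thm}

By \cite{GTS,GT}, universal maps are therefore {\it open and dense} in the Newhouse domain and among maps with an elliptic periodic point. In particular, for any number of parameters there are open sets of families in which every member is universal.

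\subsection{The standard and H\'enon families}

Consider the standard map and the area preserving H\'enon map,
$$
F_K(x,y)=(x+y+K\sin x,\ y+K\sin x),\qquad H_a(x,y)=(y,\ -x+a-y^2).
$$
The first acts on the cylinder or on the torus. The second has a saddle-center bifurcation at $a=-1$.

\begin{Thm}\label{t.explicit}
There are $K_0>0$ and $a_0>-1$ such that

1. $F_K$ is universal for every $K$ with $0<|K|\le K_0$;

2. $H_a$ is universal for every $a\in(-1,a_0]$.
\end{Thm}

In particular, some quadratic maps with rational coefficients are universal. Far from integrability we obtain the following.

\begin{Thm}\label{t.families}
1. If a smooth one-parameter family $f_\mu$ of area preserving maps generically unfolds a quadratic homoclinic tangency at $\mu=0$, then $0$ is accumulated by intervals of parameters for which $f_\mu$ is universal.

2. There is $K_1$ such that the map $F_K$ of the torus is universal for an open and dense set of $K\ge K_1$.
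\end{Thm}

Gorodetski \cite{Go} showed that the H\'enon family contains horseshoes of Hausdorff dimension arbitrarily close to $2$. The dimension of a horseshoe varies continuously, so each of the maps above has such horseshoes. For the standard map, \cite{Go} obtained this for a residual set of large parameters. Positive metric entropy for all large parameters has since been obtained in \cite{O,Sl}; we do not use these results.

The constants $r$, $K_0$ and $a_0$ come from compactness arguments and are not explicit. Two questions remain.

\medskip
{\bf Problem 1.} {\it What is the least $r$ for which Theorem \ref{t.open} holds?}

{\bf Problem 2.} {\it Is $F_K$ universal whenever it has an elliptic periodic point?}
\medskip

Several ingredients of the proof are classical. Chirikov \cite{C} observed that a separatrix map looks locally like a standard map with a slowly varying parameter. Duarte \cite{D2} and Gorodetski \cite{Go} used weak saddles with exponentially small splitting to build thick horseshoes. The reduction of that splitting to the semistandard map is Lazutkin's \cite{L}. The anti-integrable limit comes from \cite{AA}. The use of ratios of logarithms of multipliers to produce secondary tangencies goes back to the work of Gonchenko, Shilnikov and Turaev on moduli; see \cite{GTS}.

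Section \ref{s.ren} sets up holomorphic renormalizations. Sections \ref{s.sep} and \ref{s.split} show that a class of pendulum-like maps reproduces itself. In Section \ref{s.two} we find compositions of two H\'enon maps in the resulting tower, and in Section \ref{s.gain} we pass from $n$ H\'enon maps to $n+1$. Theorem \ref{t.explicit} is proved in Section \ref{s.explicit}. Theorems \ref{t.open} and \ref{t.families} are proved in Section \ref{s.open}.

\section{Holomorphic renormalizations}\label{s.ren}

Let $\bB_R\subset\C^2$ be the open ball of radius $R$, and let $\cC=(\C/2\pi\Z)\times\C$. Holomorphic maps and charts are assumed to commute with complex conjugation, and the maps that we iterate preserve $dx\wedge dy$. Such a map is {\it exact} if it preserves the integrals of $y\,dx$ over closed curves. The letters $c$ and $C$ denote positive constants that may change from line to line.

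A {\it holomorphic renormalization} of $F$ is a map $Q^{-1}\circ F^n\circ Q$ defined on a ball $\bB_R$. Here $Q$ is a holomorphic embedding of a possibly larger ball into the domain of $F$, with constant Jacobian and with image of diameter less than $1$. All intermediate iterates are required to lie in the domain of $F$.

For a set $\mathcal F$ of maps, let $\cR(\mathcal F)$ be the set of entire maps which are locally uniform limits of holomorphic renormalizations of members of $\mathcal F$, with $R\to\infty$. This set is closed, and it is invariant under conjugation by real polynomial automorphisms. Composing charts gives
\begin{equation}\label{e.trans}
\mathcal G\subset\cR(\mathcal F)\quad\Longrightarrow\quad\cR(\mathcal G)\subset\cR(\mathcal F).
\end{equation}
We say that $F$ {\it induces} $G$ if every holomorphic renormalization of $G$ is also one of $F$. This relation is transitive.

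Let $\cH_n$ be the set of maps $(x_{-1},x_0)\mapsto(x_{n-1},x_n)$ given by a recurrence
\begin{equation}\label{e.chain}
x_k^2=\mu_k+\alpha_kx_{k+1}+\beta_kx_{k-1},\qquad \prod_{k=0}^{n-1}\alpha_k=\prod_{k=0}^{n-1}\beta_k\ne0,
\end{equation}
with real $n$-periodic coefficients. These are area preserving compositions of $n$ quadratic H\'enon maps. Let $\cA$ be the closure of $\bigcup_{n\ge2}\cH_n$ in the space of entire maps.

\begin{Lm}\label{l.dense}
The set $\cA$ is closed under composition and contains every complete flow of a real polynomial Hamiltonian. If $\cA\subset\cR(F)$, then the restriction of $F$ to the real domain is universal.
\end{Lm}

\begin{proof}
We have $\cH_n\circ\cH_m\subset\cH_{n+m}$. Consider the maps $(x,y)\mapsto(y,by^2+\mu-x)$, including the limit $b=0$. For $b=\mu=0$ this is a rotation of order four. Hence $\cA$ contains the group generated by this rotation, the translations, and the shears $(x+by^2,y)$. Commutators of shears with translations give linear shears, so the group contains $SL(2,\R)$.

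By the product formulas for sums and brackets of vector fields, as in \cite{AL}, the polynomials whose flows are approximated by this group form a Lie algebra. It is $SL(2,\R)$-invariant and contains $y$, $y^2$ and $y^3$. The forms of each degree are an irreducible representation, and $\{y^3,xy^{k-1}\}$ is a nonzero multiple of $y^{k+1}$. So the algebra contains all polynomials.

Finally, by \cite{T}, every area preserving embedding of $B_1$ is a $C^\infty$ limit of compositions of maps $(x,y)\mapsto(y,P(y)-x)$ with $P$ polynomial. These belong to $\cA$.
\end{proof}

\section{The separatrix map of a weak saddle}\label{s.sep}

Let $X$ be a holomorphic Hamiltonian vector field on $\C^2$ or $\cC$. Suppose that it has a real saddle with eigenvalues $\pm1$ and a real homoclinic loop. Consider a sequence of exact maps
$$
G=\id+h\,(X+o(1)),\qquad h\to0^+,
$$
on a fixed complex neighborhood of the closure of the loop. We omit the index of the sequence and pass to subsequences freely. We write $O(h^\infty)$ for a quantity that is $O(h^N)$ for every $N$.

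By Moser's theorem \cite{M}, near the saddle of $G$ there is a chart $(\xi,\eta)$ of Jacobian $\pm1$ in which
$$
G(\xi,\eta)=(\xi e^{\lambda(J)},\ \eta e^{-\lambda(J)}),\qquad J=\xi\eta .
$$
For maps close to the identity as above, this chart is defined and bounded on a bidisc independent of $h$; see \cite[Proposition 3.1]{FS}. Indeed, the divisors in the majorant argument are at least $ch$, while the nonlinear terms are $O(h)$. We may assume that the charts and the functions $\lambda/h$ converge, and that the loop leaves along $\xi>0$ and returns along $\eta>0$.

Put $h_*=\lambda(0)=h(1+o(1))$, fix a small $c_1>0$, and set
$$
E=\frac1{h_*}\int_0^J\lambda,\qquad t^{\rm out}=\frac{\log(\xi/c_1)}{\lambda(J)},\qquad t^{\rm in}=-\frac{\log(\eta/c_1)}{\lambda(J)} .
$$
In both charts $(t^{\rm out},E)$ and $(t^{\rm in},E)$ we have $d\xi\wedge d\eta=h_*\,dt\wedge dE$, and $G$ is the shift $t\mapsto t+1$. For small $E$ near the positive axis,
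\begin{equation}\label{e.local}
t^{\rm out}-t^{\rm in}=h_*^{-1}\log(E/c_1^2)+O(|E\log E|/h).
\end{equation}

Let $T_0$ be the time in which the flow of $X$ carries $(c_1,0)$ to $(0,c_1)$, and let $N=\lfloor T_0/h\rfloor$. Near $(c_1,0)$ the maps $G^N$ converge to the time-$T_0$ map. From the outgoing chart to the incoming one, $G^N$ has the form
$$
(t,E)\mapsto(t+a(t,E),\ b(t,E)),\qquad a=O(1/h),\quad b=O(1),
$$
for $|t|<c/h$ and $|E|<c$. It commutes with the shift. So $a$ and $b$ are $1$-periodic in $t$ and extend to the strip $|\Im t|<c/h$.

After decreasing $c$, the nonconstant Fourier parts of $a$ and $b$ are $O(h^\infty)$, together with their derivatives. The Jacobian is $1$, so $\partial_Eb=1+O(h^\infty)$. With the {\it splitting function} $\Theta(t)=b(t,0)$ we obtain
\begin{equation}\label{e.global}
a=a_*+O(|E|/h)+O(h^\infty),\qquad b=\Theta(t)+E\,(1+O(h^\infty)),
\end{equation}
where $a_*$ is a real constant. Moreover,
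\begin{equation}\label{e.flux}
\int_0^1\Theta(t)\,(1+\partial_ta(t,0))\,dt=0 .
\end{equation}
To see this, join the two separatrices by a short arc to form a closed curve. The integral is proportional to the algebraic area between this curve and its image, and $G$ is exact. In particular, $A=\max_\R|\Theta|$ is $O(h^\infty)$.

\begin{Lm}\label{l.sep}
Suppose that $A>0$. Put $\rho=h_*/2\pi$ and $\theta(x)=\Theta(t_0+x/2\pi)/A$, where $t_0\in[0,1]$. There is a two-sided geometric progression of ratio $e^{2\pi\rho}$ such that, for each of its terms $K\in[h^3,h^{-1/3}]$, the map $G$ induces an exact map $\Sigma(x,y)=(x',y')$ in $\cC$ with
$$
y'=y+K\theta(x)+O(h^\infty),\qquad x'=x+\rho^{-1}\log(1+\rho y')+O(h^\infty).
$$
It is defined where $|\Im x|$, $|y|$ and $|K\theta(x)|$ are less than $2h^{-1/2}$.
\end{Lm}

\begin{proof}
For $m\in\Z$ define $E_m>0$ by $h_*^{-1}\log(E_m/c_1^2)+a_*=-m$. Put
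$$
K=\frac{A}{\rho E_m},\qquad x=2\pi(t^{\rm out}-t_0),\qquad E=E_m(1+\rho y).
$$
For $K$ in the given range, $E_m=O(h^\infty)$ and $m>0$. By \eqref{e.local} and \eqref{e.global}, $G^{N+m}$ has the stated form in these coordinates. It descends to a map $\Sigma$ in $\cC$, which is exact by \eqref{e.flux}.

Let $\Psi$ be the chart $(x,y)$ restricted to $|\Re x|<4\pi$. It is injective and contracting, and it has constant Jacobian. Let $\tilde\Sigma$ be the lift given by the formulas. Since $G$ acts as the deck transformation,
$$
G^{\,n(N+m)-k}\,\Psi(z)=\Psi\big(\tilde\Sigma^n(z)-(2\pi k,0)\big)
$$
whenever both arguments of $\Psi$ lie in its domain. This follows one return at a time, because a return changes $t$ by $O(h^{-1/2})$, which is much less than $N$. A chart $Q$ of diameter less than $1$ lifts to a chart $\tilde Q$ in the domain of $\Psi$. For a renormalization $Q^{-1}\Sigma^nQ$ on a ball, the integer $k$ is constant. Hence this map is the renormalization of $G$ with chart $\Psi\circ\tilde Q$.
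\end{proof}

\section{Splitting of separatrices for pendulum-like maps}\label{s.split}

We now introduce a class of maps that is reproduced by Lemma \ref{l.sep}. Throughout this section $w=w(x)=h\,e^{|\Im x|/2}$.

\begin{Def}
Let $\cP(h)$ be the set of exact holomorphic maps $G$ on the domain $\cD_h=\{w<1,\ |y|<1\}\subset\cC$ such that
$$
|G-F_{h^2}|\le\sqrt h\,(|y|^2+w^2).
$$
\end{Def}

\begin{Prop}\label{p.layer}
There is $h_0>0$ with the following property. For $h\le h_0$ and $G\in\cP(h)$, there are $\rho\in(h/7,h/6)$ and a two-sided geometric progression of ratio $e^{2\pi\rho}$ such that, for each of its terms $K\in[h^3,h^{-1/3}]$, the map $G$ induces an exact map
\begin{equation}\label{e.sigma}
y'=y+K\sin x+e_1,\qquad x'=x+\rho^{-1}\log(1+\rho y')+e_2,\qquad |e_1|,|e_2|\le h^5,
\end{equation}
on $\{|y|<h^{-1/2},\ Ke^{|\Im x|}<h^{-1/2}\}$. In particular, $G$ induces a member of $\cP(h_1)$ for some $h_1\in[h/3,h/2]$.
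\end{Prop}

For the last statement take $K=h_1^2$ and use $\rho^{-1}\log(1+\rho y')=y'+O(h|y'|^2)$.

For the rest it suffices to treat a subsequence of an arbitrary sequence $G\in\cP(h)$ with $h\to0$. In the variables $(x,Y)=(x,y/h)$ we are in the setting of Section \ref{s.sep}, with $X=(Y,\sin x)$ and its upper separatrix. So we must prove that $A>0$ and that, for some $t_0$,
\begin{equation}\label{e.sine}
\Theta(t)=A\big(\sin2\pi(t-t_0)+O(h^\infty)\big)\qquad\text{for }|\Im t|\le h^{-1/2}.
\end{equation}
We do this by counting the complex zeros of $\Theta$. No asymptotic formula for $A$ is needed.

\subsection{The complex separatrices}

The separatrix of the pendulum is $y=v(x)=2h\sin(x/2)$. In the coordinate $\zeta=\tan(x/4)$, $|\Re x|<2\pi$, we have
$$
v=\frac{4h\zeta}{1+\zeta^2},\qquad v'=\frac{dv}{dx}=h\,\frac{1-\zeta^2}{1+\zeta^2},\qquad vv'=h^2\sin x .
$$
Fix a small $\sigma>0$. The constants in this subsection do not depend on $\sigma$, and $h$ is small compared with $\sigma^4$. Put
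$$
\cS=\{|\zeta|<2,\ \ |\Im\zeta|-\tfrac18|\Re\zeta|<1-h/\sigma^2\},
$$
$$
d=1-|\Im\zeta|+\tfrac14|\Re\zeta|,\qquad m=\sigma h\,|1+\zeta^2|/d^{\,2}.
$$
On $\cS$ we have $h/\sigma^2\le d\le3/2$ and $d\asymp|1+\zeta^2|\asymp e^{-|\Im x|/2}$. Hence $w\asymp h/d\le\sigma^2$ and $m\asymp\sigma w$. We also regard $\cS$ as a domain in the $x$-plane.

\begin{Lm}\label{l.graph}
The local unstable manifold of the saddle of $G$ extends to an invariant holomorphic graph $y=y^u(x)$ over $\cS$, with $|y^u-v|\le m$. The local stable manifold extends in the same way to a graph $y=y^s(x)$ over $2\pi-\cS$.
\end{Lm}

\begin{proof}
For $|y|\le Cw$ and $w\le C\sigma^2$, the image $(x_1,y_1)$ of $(x,y)$ satisfies
\begin{equation}\label{e.step}
x_1=x+y+O(w^2),\qquad y_1=y+h^2\sin x+O(\sigma^2w^2).
\end{equation}
Put $z=y-v(x)$. If $\zeta\in\cS$ and $|z|\le m$, then \eqref{e.step} gives
\begin{equation}\label{e.zeta}
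\zeta_1=(1+h)\zeta+O(\sigma h),\qquad z_1=(1-v')z+O(\sigma^2w^2).
\end{equation}
The function $1-d$ is Lipschitz and homogeneous, so $d_1=d-h(1-d)+O(\sigma h)$. Since $v'+2h\zeta^2/(1+\zeta^2)=h$, we obtain
$$
\log\frac{m_1}{|1-v'|\,m}=h+\frac{2h(1-d)}{d}+O(\sigma w)=\frac{h(2-d)}d+O(\sigma w)\ge cw .
$$
Thus $m_1-|1-v'|m\ge c\sigma w^2$, and $|z_1|\le m_1$ if $\sigma$ is small.

Consider a holomorphic graph over $\cS$ with $|z|\le m$. For $\zeta_1\in\cS$, the closed disc of radius $h/4$ about $\zeta_1/(1+h)$ lies in $\cS$. By \eqref{e.zeta} and Rouch\'e's theorem, exactly one point of the graph is mapped to a point over $\zeta_1$. So the graph transform is a continuous self-map of the compact convex set of real holomorphic functions on $\cS$ bounded by $m$. It has a fixed point by the Schauder--Tychonoff theorem.

On this invariant graph every backward orbit enters the disc $|\zeta|<1/2$, and the inverse branch maps this disc strictly into itself. So backward orbits converge to a fixed point with $\zeta=O(\sigma)$, which must be the saddle.

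For the stable manifold, conjugate the local inverse of $G$ by $(x,y)\mapsto(2\pi-x,y)$. The resulting map satisfies \eqref{e.step} as well.
\end{proof}

Both graphs are defined over a rectangle $\{|\Re x-\pi|<c,\ w<c\sigma^2\}$. Let $\Pi$ be the same rectangle with a smaller $c$, so that Cauchy's estimates apply on it. It has fixed width and length $O(\log(1/h))$. Put $D=y^u-y^s$, and let $g(x)$ be the first coordinate of $G(x,y^u(x))$. On $\Pi$,
\begin{equation}\label{e.cocycle}
g(x)=x+v+O(\sigma w),\qquad g'=1+O(w),\qquad D\circ g=(1+O(w))\,D .
\end{equation}
The last relation holds because $(y-y^s(x))\circ G$ vanishes on the stable graph and has $y$-derivative $1+O(w)$.

\subsection{The semistandard map}

For $\Im x>0$ put
$$
u=-ix+\log(h^2/2),\qquad p=-iy,\qquad \tau=-2e^{ix/2}/h,
$$
so that $e^u=2/\tau^2$ and $|\tau|=2/w$. The line $\Re x=\pi$ corresponds to the negative imaginary $\tau$-axis. In the coordinates $(u,p)$, the maps $G$ converge locally uniformly to the semistandard map $(u,p)\mapsto(u+p+e^u,\ p+e^u)$. We use the following known result. The asymptotics are due to Lazutkin \cite{L} and Gelfreich \cite{G}, and the nonvanishing of the constant is due to Suris \cite{Su}.

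\begin{ThmA}
The equation $u(\tau+1)-2u(\tau)+u(\tau-1)=e^{u(\tau)}$ has solutions
$$
u^\pm(\tau)=\log(2/\tau^2)+O(\tau^{-2}),
$$
holomorphic for large $|\tau|$ in the sectors $|\arg(\pm\tau)|<3\pi/4$. Choose the same branch of the logarithm on the negative imaginary axis. Then, as $\tau\to\infty$ in a sector about this axis,
$$
u^+(\tau)-u^-(\tau)=(\Theta_1+o(1))\,\tau^2e^{-2\pi i\tau},\qquad\Theta_1\ne0 .
$$
\end{ThmA}

The curves $(u^\pm(\tau),\,u^\pm(\tau)-u^\pm(\tau-1))$ are invariant graphs
$$
p=p^\pm(u)=-2/\tau+O(\tau^{-2}),
$$
with slope $-1/\tau+O(\tau^{-2})$. Their parameter differs from the coordinate $\tau$ by $O(1/\tau)$. By Cauchy's estimate, the derivative of $e^{2\pi i\tau}(u^+-u^-)$ is $(2\Theta_1+o(1))\tau$. Therefore
\begin{equation}\label{e.inner}
p^+-p^-=(3\Theta_1+o(1))\,\tau e^{-2\pi i\tau}.
\end{equation}

We claim that the graphs $y^u$ converge to $p^-$. Any limit of them is an invariant graph with $p=O(1/\tau)$. By \eqref{e.zeta}, a backward step on it changes $\tau$ by $-1+O(\sigma)$. So backward orbits go to infinity in a narrow sector about the negative real axis. A forward step multiplies $p-p^-(u)$ by $1+1/\tau+O(\tau^{-2})$, which has modulus less than $1$ in that sector. Thus $|p-p^-(u)|$ is eventually nondecreasing along a backward orbit. It also tends to zero, so it vanishes. In the same way, the graphs $y^s$ converge to $p^+$.

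\subsection{Counting homoclinic orbits}

\begin{proof}[Proof of \eqref{e.sine}]
Fix a large $T$, and let $x_+\in\Pi$ be the point with $\tau=-iT$. By \eqref{e.inner}, for small $h$ the function $D$ is bounded away from zero on the segment $[x_+,g(x_+)]$. Its argument changes along this segment by $-2\pi$, up to an error less than $1$.

Let $\ell$ be the vertical segment $[\bar x_+,x_+]$, moved slightly if it contains a zero of $D$. On the line $\Re x=\pi$ we have $v>0$ and $v\asymp w$. So by \eqref{e.cocycle} the curves $\ell$ and $g(\ell)$, with the two segments joining their ends, bound a fundamental region $\Omega$ for $g$. Again by \eqref{e.cocycle}, the changes of $\arg D$ along $\ell$ and $g(\ell)$ agree up to $O(1/T)$. By symmetry, each of the two ends contributes about $2\pi$. The argument principle shows that $D$ has exactly two zeros in $\Omega$.

Now follow the point $(t^{\rm out},E)=(t,0)$ for $N_1$ steps, where $N_1$ is chosen so that the orbit with $t=0$ arrives near $x=\pi$. Let $x(t)$ be the resulting abscissa. As a function of $ht$, it converges to the time parametrization of the pendulum separatrix. So for $|t|<c/h$ it is univalent, takes values in $\Pi$, and conjugates the shift to $g$. Near this piece of the separatrix, $(y-y^s(x))/h$ and $E\circ G^{N-N_1}$ are uniformly nondegenerate defining functions of the same curve. Hence
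$$
|D(x(t))|\asymp h\,|\Theta(t)| .
$$
After decreasing $c$, every orbit $x(t+k)$ with $|\Im t|<c/h$ meets $\Omega$. So $\Theta$ has at most two zeros modulo $1$ in this strip, counted with multiplicity. In particular $A>0$. By \eqref{e.flux} the function $\Theta$ changes sign, so there are exactly two zeros $t_1,t_2$, and they are real. Therefore
$$
\Theta(t)=\pm\sin\pi(t-t_1)\,\sin\pi(t-t_2)\,e^{\psi(t)},
$$
where $\psi$ is holomorphic, real on $\R$ and $1$-periodic. The maximum principle gives $\Re\psi\le C$.

On $\Pi$ we have $|D|\le1$, while $|D(x_+)|$ is bounded below. Apply the three circles theorem along a chain of $O(\log(1/h))$ discs of fixed radius. It gives $\sup|D|\ge\exp(-h^{-C})$ on any fixed disc about $x=\pi$. Hence $\Re\psi\ge-h^{-C}$ at some point with $|\Im t|<c/4h$. By Harnack's inequality, $|\psi'|\le h^{-C}$ for $|\Im t|<c/2h$. Since $\psi'$ is periodic with mean zero, it is $O(e^{-c'/h})$ for $|\Im t|<c/4h$, with $c'>0$.

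So for $|\Im t|\le h^{-1/2}$, the function $\Theta$ is a constant multiple of
$$
\sin2\pi(t-t_0)+b_0+O(h^\infty),\qquad |b_0|\le1 .
$$
Finally, \eqref{e.flux} gives $b_0=O(h^\infty)$. This proves \eqref{e.sine}, and with it Proposition \ref{p.layer}.
\end{proof}

\section{Two H\'enon maps in a tower of stochastic layers}\label{s.two}

Let $\cH_2^0\subset\cH_2$ be the subfamily with $\alpha_k=\beta_k$. Up to rescaling of the variables, it consists of the recurrences
\begin{equation}\label{e.two}
z_k^2=\mu_k+z_{k+1}+z_{k-1},\qquad \mu_{k+2}=\mu_k .
\end{equation}
Its two parameters will be supplied by the numbers $K$ and $\rho$ in \eqref{e.sigma}.

\begin{Prop}\label{p.two}
If $G\in\cP(h)$ and $h\le h_0$, then $\cH_2^0\subset\cR(G)$.
\end{Prop}

\begin{proof}
Iterating Proposition \ref{p.layer}, we see that $G$ induces maps $\Sigma$ of the form \eqref{e.sigma} along a sequence $\rho\to0$. Fix $\kappa\in\R$ and $\chi>0$.

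For large $L$, the function $\varphi(x)=2x+L\sin x$ has a critical point $c_*$ near $\pi/2$, with critical value $L+\pi+o(1)$. So we can choose $L$ with
$$
\varphi(c_*)\in2\pi\Z,\qquad \rho L^5\to\chi .
$$
Choose also $b_*=\pi/6+O(1/L)$ with $\varphi(b_*)\in2\pi\Z$. Write orbits as $(x_k,y_{k-1})$. The map $F_L$ of the cylinder has an orbit of period four with
$$
(x^*_0,\dots,x^*_3)=(c_*,b_*,-c_*,-b_*),\qquad (y^*_{-1},\dots,y^*_2)=(-L/2,\,L/2,\,L,\,0)+O(1).
$$
Near $L$, the admissible values of $K$ have spacing $O(\rho L)=O(L^{-4})$. So we can take $K=L+(\kappa+o(1))L^{-3}$.

Orbits of $\Sigma$ near this periodic orbit satisfy, modulo $2\pi$,
$$
x_{k+1}+x_{k-1}=\varphi(x_k)+(K-L)\sin x_k-\tfrac\rho2(y_k^2-y_{k-1}^2)+O(L^{-7}),
$$
where we define $x_{-1}=x_0-y_{-1}+\frac\rho2y_{-1}^2$. Put $x_k=x_k^*+L^{-2}\xi_k$ for even $k$ and $x_k=x_k^*+L^{-3}\xi_k$ for odd $k$. For bounded complex $\xi_k$, the equations for $k=0,1,2,3$ converge to
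\begin{align*}
\xi_1+\xi_{-1}&=\kappa-\tfrac12\xi_0^2, & \xi_2+\xi_0&=\tfrac{\sqrt3}2\,\xi_1,\\
\xi_3+\xi_1&=\tfrac12\xi_2^2-\kappa+\tfrac12\chi, & \xi_4+\xi_2&=\tfrac{\sqrt3}2\,\xi_3 .
\end{align*}
Along these steps $y_k-y_k^*=O(L^{-2})$. Take the affine chart
$$
Q(\xi_{-1},\xi_0)=\big(c_*+L^{-2}\xi_0,\ \ y_{-1}^*+\tfrac\rho2(y_{-1}^*)^2+L^{-2}\xi_0-L^{-3}\xi_{-1}\big).
$$
Then $Q^{-1}\Sigma^4Q$ converges to the map $(\xi_{-1},\xi_0)\mapsto(\xi_3,\xi_4)$ defined by the four equations.

Eliminate the odd variables and put $\xi_{2k}=(-1)^k\frac4{\sqrt3}(z_k-1)$. This gives \eqref{e.two} with
$$
\mu_0=\tfrac38\kappa-1,\qquad \mu_1=\mu_0-\tfrac3{16}\chi .
$$
So all pairs with $\mu_1<\mu_0$ occur. Exchanging $\mu_0$ and $\mu_1$ is a conjugation by a H\'enon map, and $\cR(G)$ is closed. Hence all pairs occur.
\end{proof}

\section{Compositions of H\'enon maps: one more factor}\label{s.gain}

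\begin{Prop}\label{p.gain}
We have $\cH_2\subset\cR(\cH_2^0)$, and $\cH_{n+1}\subset\cR(\cH_n)$ for all $n\ge2$.
\end{Prop}

We prove both statements together. Put $m=1$ and $n=2$ for the family $\cH_2^0$, and put $m=n$ for the family $\cH_n$. The goal is to obtain $\cH_{m+1}$.

We will construct orbits that pass through $m+1$ folds, joined by long hyperbolic stretches. The $m+1$ critical values are tuned by parameters of the family. The couplings between the folds are tuned by the lengths and itineraries of the stretches, and these cost no parameters.

\subsection{Hyperbolic stretches}

For small $\delta>0$, consider the following case of \eqref{e.chain}. Congruences are modulo $n$.
\begin{equation}\label{e.regime}
\begin{aligned}
x_k^2&=1+\delta\,(a_kx_{k+1}+b_kx_{k-1}), && k\not\equiv0,\\
x_k^2&=\mu+(1+x_{k+1})+\gamma\,(1+x_{k-1}), && k\equiv0,
\end{aligned}
\qquad\quad \gamma=\prod_{k=1}^{n-1}\frac{a_k}{b_k}.
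\end{equation}
The parameter $\mu$ is near $0$, and the $a_k,b_k$ are near $1$, except that for the family $\cH_2$ we take $a_1$ near $2$. For $\cH_2^0$ we impose $a_1=b_1$. We keep the notation $\alpha_k,\beta_k$ for the coefficients of $x_{k+1},x_{k-1}$.

A {\it word} $w$ of length $L$ is a sequence of signs $\sigma_k$, $0<k<Ln$, such that no site $k\equiv0$ has two negative neighbors. Fix complex boundary values $x_0=x$ and $x_{Ln}=x'$ of modulus less than $4$. Write \eqref{e.regime} at the interior sites as $x_k=\sigma_k\sqrt{\cdots}$.

At a site $k\equiv0$ the radicand is near $2$, $2\gamma$ or $2+2\gamma$. Substituting these equations into the others gives a contraction of finite range, with constant $O(\delta)$, for the remaining variables. So there is a unique solution with $x_k=\sigma_k+O(\delta)$ for $k\not\equiv0$. It is holomorphic in $x$, $x'$ and the parameters.

The solution is {\it local}: changing the signs or the boundary conditions at distance at least $j$ from $k$ changes $x_k$ by $O(2^{-j})$. The same construction applies to half-infinite and infinite words.

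Put $X_w^+(x,x')=x_1$ and $X_w^-(x,x')=x_{Ln-1}$. The linearized system is tridiagonal, with determinant $\prod d_k$, where
$$
d_1=2x_1,\qquad d_k=2x_k-\alpha_{k-1}\beta_k/d_{k-1}=2x_k+O(\delta).
$$
The numbers $d_k$ are local as well. Cramer's rule and the condition in \eqref{e.chain} give
\begin{equation}\label{e.coupling}
\frac{\partial X_w^+}{\partial x'}=\gamma\,\frac{\partial X_w^-}{\partial x}=e_w(x,x'):=\prod_{0<k<Ln}\frac{\alpha_k}{d_k}.
\end{equation}
For real data, the sign of $e_w$ is $\prod\sigma_k$.

For the infinite word of plus signs, let $e^{-\lambda}$ be the product of $\alpha_k/d_k$ over a period. A {\it defect of type $i$} is an isolated minus sign at a site $k\equiv i$. By locality, inserting one such defect into the infinite word multiplies $\prod d_k^{-1}$ by a well-defined number $\kappa_i<0$.

Consider a word with $p_i$ defects of type $i$. Suppose that there are $O(l)$ defects, at distance at least $l$ from each other and from the ends. Suppose also that all other signs are plus, except possibly the first and the last. Then locality gives, as $l\to\infty$,
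\begin{equation}\label{e.product}
e_w(x,x')=(1+o(1))\;c(x,x')\;e^{-\lambda L}\prod_i\kappa_i^{p_i},
\end{equation}
uniformly in all data. The function $c$ is continuous and nonvanishing, and depends on $w$ only through its first and last signs.

Now let $u$ be a word on the sites $k>0$ and $v$ a word on the sites $k<0$, with $\sigma_1=\sigma_{-1}=-1$. Equation \eqref{e.regime} at the site $0$ reads $q_{v,u}(x_0)=0$, where
$$
q_{v,u}(x)=x^2-\mu-(1+X_u^+(x))-\gamma\,(1+X_v^-(x))=x^2-\mu+O(\delta).
$$
We call such a site a {\it fold}. Let $\nu(v,u)$ be the minimum of $q_{v,u}$ on $[-1,1]$. Let $\nu_\infty$ be this minimum when all the other signs are plus. Finally, put
$$
\theta_i=\lambda^{-1}\log|\kappa_i| .
$$

\subsection{Independence of the multipliers}

\begin{Lm}\label{l.rank}
For small $\delta$ there is a parameter at which $\nu_\infty=0$ and the differentials of $\nu_\infty,\theta_0,\dots,\theta_{m-1}$ are independent.
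\end{Lm}

\begin{proof}
All error terms below are holomorphic in the parameters, so the estimates can be differentiated. Since $\nu_\infty=-\mu+O(\delta)$, the equation $\nu_\infty=0$ defines a hypersurface $\mu=\mu(a,b)=O(\delta)$. We work on this hypersurface. Put $t=\sqrt{2+2\gamma}$. Then
$$
\lambda=(n-1)\log(1/\delta)+n\log2+\log t-\textstyle\sum\log a_k+O(\delta).
$$

A defect of type $1$ changes $x_k^2$ at its left neighbor from $2+2\gamma$ to $2\gamma$, up to $O(\delta)$. A defect of type $-1$ changes it at its right neighbor to $2$. So for $n\ge3$,
$$
\log|\kappa_{\pm1}|=\phi_\pm+O(\delta),\qquad \phi_+=\tfrac12\log(1+1/\gamma),\quad\phi_-=\tfrac12\log(1+\gamma).
$$
For $n=2$ we get $\log|\kappa_1|=\phi_++\phi_-+O(\delta)$.

For $i\not\equiv\pm1$ we claim that
\begin{equation}\label{e.kappa}
\log|\kappa_i|=\delta\,(A_i\,a_{i-1}+B_i\,b_{i+1})+O(\delta^2),
\end{equation}
where $A_i,B_i>0$ depend only on $\gamma$. We use
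$$
\log|d_k|=\log|2x_k|-\frac{\alpha_{k-1}\beta_k}{4x_{k-1}x_k}+O(\delta^2).
$$
To first order, a defect at the site $i$ decreases $x_{i-1}$ by $\delta a_{i-1}|x_i|$ and decreases $x_{i+1}$ by $\delta b_{i+1}|x_i|$. If $i\pm2\equiv0$, then $x_{i\pm2}$ decreases in proportion to $x_{i\pm1}$. For $i\not\equiv0$ there are no other changes of order $\delta$. For $i\equiv0$ there are two more. The term $\log|x_i|$ changes by $-\delta(b_1+\gamma a_{-1})/2t$, and the two fractions that contain $x_i$ change by the opposite amount. These cancel, which proves \eqref{e.kappa}.

We now choose $m$ of the variables. Suppose that, along a sequence $\delta\to0$, a unit vector in these variables annihilates $d\theta_0,\dots,d\theta_{m-1}$. On this vector,
$$
d\log\log|\kappa_i|=d\lambda/\lambda\to0,\qquad 0\le i<m .
$$

For $\cH_2^0$ use the variable $a_1=b_1$. The equation $i=0$ gives $da_1\to0$, a contradiction.

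For $\cH_2$ use $a_1,b_1$. Since $(\phi_++\phi_-)'(2)\ne0$, the equation $i=1$ gives $d\gamma\to0$. The equation $i=0$ then gives $da_1,db_1\to0$, a contradiction.

For $n\ge3$ use $a_1,\dots,a_{n-1},b_2$. The derivatives of $\log\phi_+$ and $\log\phi_-$ have opposite signs. So the equations $i\equiv\pm1$ give $d\gamma=O(\delta)$ and $d\lambda=O(\delta\lambda)\to0$. The variable $b_2$ does not appear explicitly in \eqref{e.kappa}, so the other equations give $da_k\to0$ for $k\ne n-2$. Then $d\lambda\to0$ gives $da_{n-2}\to0$, and $d\gamma\to0$ gives $db_2\to0$. This is again a contradiction.
\end{proof}

\subsection{A cycle of $m+1$ folds}

\begin{proof}[Proof of Proposition \ref{p.gain}]
Fix $\delta$, and put $\omega_j=\theta_0+\dots+\theta_{j-1}$. By Lemma \ref{l.rank} there is an $(m+1)$-dimensional subfamily with local coordinates $(\nu_\infty,\omega_1,\dots,\omega_m)$. Choose a base point $(0,\omega_1^*,\dots,\omega_m^*)$ with $\theta_0=\omega_1^*$ irrational. For large $l$, consider the box
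$$
P_l=\{|\nu_\infty|\le l^{-1/2},\ \ |\omega_j-\omega_j^*|\le l^{-1/2}\text{ for }1\le j\le m\}.
$$

{\it Step 1: the folds.} We define half-infinite words with $\sigma_{\pm1}=-1$. All defects are placed at distance at least $l$ from each other and from the origin.

The word $u_0$ has $2l$ defects of type $j-1$ between the sites $(j-1)l^3n$ and $jl^3n$, for each $j=1,\dots,m$. The word $v_0$ has a single defect, at the site $-ln$. For $1\le j\le m$, obtain $u_j$ from $u_0$ by adding a defect at the site $jl^3n$. Obtain $v_j$ from $v_0$ by adding a defect at the site $-L_jn$, where
$$
L_j=jl^3-\lfloor2l\omega_j^*\rfloor .
$$
Put $\nu_j=\nu(v_j,u_j)$.

At an added defect, the solution moves from about $t$ to about $-t$. Integrate \eqref{e.coupling} for the finite word between the origin and that site, and use \eqref{e.product}. This word has an odd number of minus signs for $u_j$ and an even number for $v_j$. So for $x\in[-1,1]$,
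$$
X_{u_j}^+-X_{u_0}^+\asymp e^{-\lambda(jl^3-2l\omega_j)},\qquad -(X_{v_j}^--X_{v_0}^-)\asymp e^{-\lambda L_j},
$$
where both left-hand sides are positive. Their ratio is $\asymp e^{2l\lambda(\omega_j-\omega_j^*)}$.

It follows that $\nu_j-\nu_0$ has opposite signs on the two faces $\omega_j-\omega_j^*=\pm l^{-1/2}$ of $P_l$, and has modulus at least $e^{-Cl^3}$ there. Also, $\nu_0=\nu_\infty+O(2^{-l})$ has opposite signs on the faces $\nu_\infty=\pm l^{-1/2}$.

{\it Step 2: the stretches.} For $j\in\Z/(m+1)$, fix integers $c_j$ and $p_j\ge3$. Let $w_j$ be a word of length $l^4+c_j$ that begins like $u_j$ and ends like $v_{j+1}$. Add defects of type $0$ near its middle, so that it has $2l+p_j$ defects of this type in total.

Concatenate these words periodically, and let $z_j$ be the value of the orbit at the fold between $w_{j-1}$ and $w_j$. The equation at this fold is $q_j=0$, where
$$
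q_j=z_j^2-\mu-\big(1+X_{w_j}^+(z_j,z_{j+1})\big)-\gamma\big(1+X^-_{w_{j-1}}(z_{j-1},z_j)\big).
$$
The system $\partial q_j/\partial z_j=0$ is a contraction. So it has a unique small periodic solution $(z_j^*)$, which is continuous in the parameters. As $l\to\infty$, all the $z_j^*$ tend to the critical point $z^*$ of the function $q_{v,u}$ without defects. By locality, the value of $q_j$ at $(z_j^*)$ is $\hat\nu_j=\nu_j+O(2^{-l^4/3})$.

Define the following function on $P_l$:
$$
s=c(z^*,z^*)\,e^{-\lambda l^4}\prod_{i=0}^{m-1}\kappa_i^{2l}.
$$
By \eqref{e.product}, uniformly on $P_l$ and for arguments tending to $z^*$,
$$
e_{w_j}/s\to\varepsilon_j:=e^{-\lambda c_j}\kappa_0^{p_j},
$$
where the right-hand side is evaluated at the base point. Since $\theta_0$ is irrational there and $\kappa_0<0$, the numbers $\varepsilon_j$ can be chosen independently in a dense subset of $\R$.

{\it Step 3: the parameter.} Fix real numbers $M_0,\dots,M_m$. The quantities $s^2$ and $\hat\nu_j-\nu_j$ are much smaller than $e^{-Cl^3}$. So by Step 1 each of the functions
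$$
\hat\nu_0+M_0s^2,\qquad \hat\nu_j-\hat\nu_0+(M_j-M_0)s^2\quad(1\le j\le m)
$$
has opposite signs on the corresponding pair of faces of $P_l$. By the Poincar\'e--Miranda theorem, there is a parameter in $P_l$ with $\hat\nu_j=-M_js^2$ for all $j$.

{\it Step 4: the limit.} At this parameter put $z_j=z_j^*+s\xi_j$. By \eqref{e.coupling} and Taylor's formula, locally uniformly for complex $\xi$,
\begin{equation}\label{e.limit}
s^{-2}q_j\to k_*\xi_j^2-M_j-\varepsilon_j\xi_{j+1}-\varepsilon_{j-1}\xi_{j-1},
\end{equation}
where $k_*=1+O(\delta)$ depends only on the base point. In the plane of the pairs $(x_{-1},x_0)$, use the chart
$$
Q(\xi_{-1},\xi_0)=\big(X^-_{w_{-1}}(z_{-1}^*,z_0)+\gamma^{-1}s^2\varepsilon_{-1}\xi_{-1},\ \ z_0\big),\qquad z_0=z_0^*+s\xi_0 .
$$
It is injective and has constant Jacobian.

Start from the point $Q(\xi_{-1},\xi_0)$. By \eqref{e.limit}, the equations at the folds $0,\dots,m$ can be solved successively for bounded $\xi_1,\dots,\xi_{m+1}$. Filling in the stretches gives the orbit of the initial point. After a whole number of periods of \eqref{e.regime}, it arrives at $Q(\xi_m+o(1),\xi_{m+1})$. Hence these renormalizations converge to the map of $\cH_{m+1}$ defined by the right-hand side of \eqref{e.limit}.

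Taking the closure, we obtain all recurrences \eqref{e.chain} of period $m+1$ with $\alpha_j=\beta_{j+1}$. A substitution $x_j\mapsto t_jx_j$ multiplies $\alpha_j/\beta_{j+1}$ by $(t_{j+1}/t_j)^3$. Since $\prod\alpha_j=\prod\beta_j$, a real periodic substitution brings any member of $\cH_{m+1}$ to this form.
\end{proof}

\section{Universality of the standard and H\'enon maps: the proof}\label{s.explicit}

Propositions \ref{p.two} and \ref{p.gain}, together with \eqref{e.trans}, give the following.

\begin{Prop}\label{p.all}
If $G\in\cP(h)$ and $h\le h_0$, then $\cA\subset\cR(G)$.
\end{Prop}

After an affine rescaling, $H_a$ has the form $\id+h(X+o(1))$ as $a\to-1^+$. Here $h$ is the logarithm of the multiplier of the saddle, and $X$ is a constant multiple of the field of $\ddot\xi=1-\xi^2$. We use the following result of Gelfreich, Sauzin and Br\"annstr\"om \cite{GS,BG}, in the form given in \cite[Section 4]{Go}; see also \cite{BGM}.

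\begin{ThmB}
Near a fixed compact arc of the homoclinic loop there are real area preserving coordinates $(T,I)$, bounded in $C^3$ together with their inverses uniformly in $h$, with the following properties. The rescaled H\'enon map is $(T,I)\mapsto(T+h,I)$. The unstable separatrix is $\{I=0\}$, and $e^T$ is its linearizing parameter. The stable separatrix is the graph
$$
I=C_0\,h^{-6}e^{-2\pi^2/h}\big(\sin(2\pi T/h)+O(h)\big),\qquad C_0\ne0 .
$$
\end{ThmB}

\begin{proof}[Proof of Theorem \ref{t.explicit}]
We have $F_{h^2}\in\cP(h)$, and $F_{-K}$ is conjugate to $F_K$ by $x\mapsto x+\pi$. So part 1 follows from Proposition \ref{p.all} and Lemma \ref{l.dense}, with $K_0=h_0^2$.

For part 2, take any sequence $a\to-1^+$ and apply Section \ref{s.sep}. On a fundamental domain, which has length $O(h)$, both $\Theta$ and the function in Theorem B are asymptotically proportional to the distance between the separatrices. Hence $A\ge e^{-C/h}$, and for a suitable $t_0$ we have $\theta(x)\to\sin x$ on $\R$.

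The $k$-th Fourier coefficient of $\Theta$ is $O(e^{-c|k|/h})$. So on any fixed strip, $\theta$ differs by $o(1)$ from a trigonometric polynomial of bounded degree. Therefore $\theta(x)\to\sin x$ locally uniformly in $\C$.

In Lemma \ref{l.sep} choose $K\to h_0^2$. The induced maps converge to $F_{h_0^2}$ uniformly on $\cD_{h_0}$, so they eventually belong to $\cP(h_0)$. Thus every sequence $a\to-1^+$ has a subsequence of universal maps, which proves part 2.
\end{proof}

\section{Openness of universality: the proof}\label{s.open}

We first find a ball of holomorphic maps that renormalizes into its own interior. We then show that this renormalization contracts the $C^r$ distance to the ball.

\subsection{A self-reproducing ball of holomorphic maps}

For large $I_0$, consider the chart
$$
\Phi(x,y)=\sqrt{2(I_0+y)}\,(\cos x,\sin x),
$$
which has constant Jacobian. Let $g_0$ be the translation by $(0,h_0^2/\sqrt{2I_0})$, followed by the map that rotates $(X,Y)$ about the origin through the angle $\frac12(X^2+Y^2)-I_0$. By Lemma \ref{l.dense}, $g_0\in\cA$. As $I_0\to\infty$, the maps $\Phi^{-1}g_0\Phi$ converge to $F_{h_0^2}$ uniformly on $\cD_{h_0}$.

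Fix a large $I_0$, and fix $R$ with $\overline{\Phi(\cD_{h_0})}\subset\bB_R$. Let $\cK$ be the set of holomorphic area preserving maps $F$ on $\bB_{R+1}$ with $|F-g_0|\le\eta$. It is compact for locally uniform convergence. If $\eta$ is small, then $\Phi^{-1}F\Phi\in\cP(h_0)$ for all $F\in\cK$; exactness holds because $F$ is defined on a ball.

By Proposition \ref{p.all}, every $F\in\cK$ is universal on the interior of $B_R$. Moreover, $F$ has renormalizations $\tilde F=Q^{-1}F^nQ$ arbitrarily close to $g_0$ on arbitrarily large balls, with all the maps $F^jQ$, $0\le j\le n$, taking values in $\bB_R$. By Cauchy's estimate we can therefore arrange that
\begin{equation}\label{e.cover}
|\tilde F-g_0|<\eta/2,\qquad \|D(F^jQ)\|<1/3\quad(0\le j\le n)
\end{equation}
on the closure of $\bB_{R+4}$. The same pair $(Q,n)$ works on a closed neighborhood of $F$ in $\cK$. By compactness, {\it finitely many} pairs serve all of $\cK$. We fix them before choosing $r$.

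\subsection{Smooth perturbations}

Let $\cU(\nu)$ be the set of area preserving $C^\infty$ maps $f:B_R\to\R^2$ such that $\|f-F\|_{C^r}\le\nu$ for some $F\in\cK$. Derivatives are measured by their norms as multilinear maps, and the $C^r$ norm is the maximum over the orders $0,\dots,r$.

\begin{Lm}\label{l.contract}
There are $r$ and $\nu_0>0$ such that, for $\nu\le\nu_0$ and $f\in\cU(\nu)$, one of the finitely many maps $\tilde f=Q^{-1}f^nQ$ belongs to $\cU(\nu/2)$. Moreover, for every $k>r$,
\begin{equation}\label{e.high}
\sup\|D^k\tilde f\|\le\tfrac12\sup\|D^kf\|+C_k,
\end{equation}
where $C_k$ depends only on $k$ and on a bound for $\|f\|_{C^{k-1}}$.
\end{Lm}

\begin{proof}
Constants denoted by $\Lambda$ do not depend on $r$. The other constants may depend on $r$, but not on $\nu$. Call a map $u$ {\it $\theta$-tame} if $\|u\|_{C^r}\le C\nu$ and
$$
D^ru=U+V,\qquad \sup\|U\|\le\theta\nu,\qquad \sup\|V\|+\operatorname{Lip}V\le C\nu .
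$$

Let $F\in\cK$ be $\nu$-close to $f$, and let $(Q,n)$ be a pair that serves $F$. On $B_{R+4}$ put $f_j=f^jQ$, $F_j=F^jQ$ and $u_j=f_j-F_j$. For small $\nu$ these maps are defined, $\|u_j\|_{C^r}=O(\nu)$, and $\|Df_j\|\le1/2$. We have
$$
u_{j+1}=(f-F)\circ f_j+(F\circ f_j-F\circ F_j).
$$
The chain rule gives
$$
D^ru_{j+1}=DF(F_j)\,D^ru_j+D^r(f-F)(f_j)[Df_j,\dots,Df_j]+V_j+O(\nu^2).
$$
Here $V_j$ involves only derivatives of $f-F$ and $u_j$ of order less than $r$, so its Lipschitz norm is $O(\nu)$. The second term has norm at most $2^{-r}\nu$. By induction, $u_n$ is $\Lambda2^{-r}$-tame for small $\nu$.

On $B_{R+3}$ write $f_n=F_n\circ\phi$, with $\phi$ close to the identity. Then $\tilde f=\tilde F\circ\phi$ and $\phi$ preserves area. Differentiating $u_n=F_n\circ\phi-F_n$ in the same way shows that $\phi-\id$ is $\Lambda2^{-r}$-tame.

Let $S$ be the generating function of $\phi(x,y)=(X,Y)$, so that
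$$
X=x+S_Y(x,Y),\qquad y=Y+S_x(x,Y),\qquad S(0)=0 .
$$
The map $(x,y)\mapsto(x,Y)$ is $O(\nu)$-close to the identity in $C^r$. Hence $\nabla S$ is $\Lambda2^{-r}$-tame on $B_{R+2}$.

Multiply $S$ by a cutoff function equal to $1$ on $B_{R+3/2}$, and convolve with a Gaussian of width $\epsilon$. The result $S_\epsilon$ is entire, and $|S_\epsilon|\le C_\epsilon\nu$ on $\bB_{R+3}$. On $B_{R+1}$, the derivatives of $\nabla S-\nabla S_\epsilon$ of order less than $r$ are at most $C\epsilon\nu$. By tameness, the derivative of order $r$ is at most $(\Lambda2^{-r}+C\epsilon)\nu$.

Let $\psi$ be the holomorphic area preserving map generated by $S_\epsilon$. It is $C_\epsilon\nu$-close to the identity on $\bB_{R+2}$. On $B_R$, the difference $\phi-\psi$ satisfies the same bounds as $\nabla S-\nabla S_\epsilon$, up to an error $C_\epsilon\nu^2$.

By \eqref{e.cover}, the map $F'=\tilde F\circ\psi$ belongs to $\cK$ for small $\nu$. In the $r$-th derivative of $\tilde F\circ\phi-\tilde F\circ\psi$, the term $D^r(\phi-\psi)$ is multiplied only by $D\tilde F$. Therefore
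$$
\|\tilde f-F'\|_{C^r}\le(\Lambda2^{-r}+C\epsilon+C_\epsilon\nu)\,\nu .
$$
Choose $r$, then $\epsilon$, and then $\nu_0$, so that the factor in parentheses is at most $1/2$.

For \eqref{e.high}, the chain rule gives
$$
\|D^kf_{j+1}\|\le\Lambda\|D^kf_j\|+2^{-k}\sup\|D^kf\|+C_k .
$$
Hence $\|D^k\tilde f\|\le\Lambda2^{-k}\sup\|D^kf\|+C_k$, with $\Lambda$ independent of $k$. We may assume that $r$ was chosen with $\Lambda2^{-r}\le1/2$ for this constant too.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t.open}]
Let $f\in\cU(\nu_0)$. Iterating Lemma \ref{l.contract} gives renormalized iterations $f^{(i)}\in\cU(2^{-i}\nu_0)$ of $f$. By \eqref{e.high} and induction on $k$, they are bounded in every $C^k$ norm. So a subsequence converges in $C^\infty(B_R)$ to some $F\in\cK$.

The map $F$ is universal on the interior of $B_R$. Each of its renormalized iterations on $B_1$ is a $C^\infty$ limit of renormalized iterations of the maps $f^{(i)}$, and hence of $f$. Thus every $f\in\cU(\nu_0)$ is universal.

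Now let $f_0\in\mathrm{Diff}^{\,\infty}(M,\omega)$ be universal. After a linear rescaling, some renormalized iteration $Q^{-1}f_0^nQ$ is $\nu_0/2$-close to $g_0$ in $C^r(B_R)$. If $f$ is sufficiently $C^r$-close to $f_0$ on a suitable compact set, then $Q^{-1}f^nQ\in\cU(\nu_0)$. Hence $f$ is universal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.families}]
Fix $a\in(-1,a_0]$. By Theorem \ref{t.explicit} and the preceding proof, every smooth area preserving map that is $C^r$-close to $H_a$ on a large disc is universal.

In a generic unfolding of a quadratic homoclinic tangency, there are parameters $\mu_j\to0$ and renormalized iterations of $f_{\mu_j}$ that converge to $H_a$ in $C^r$ on compact sets; see \cite{MR,GTS} and \cite[Theorem 4.7]{BFP}. So $f_{\mu_j}$ is universal for large $j$. By Theorem \ref{t.open}, so is $f_\mu$ for $\mu$ near $\mu_j$. This proves part 1.

Duarte \cite[Theorem C]{D1} proved that the standard family on the torus generically unfolds a quadratic homoclinic tangency at a dense set of sufficiently large parameters. So part 2 follows from part 1.
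\end{proof}

\end{document}
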